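\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{Radiation and Relaxation in the Time-Dependent Hartree--Fock Equation with Bound States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time-dependent Hartree--Fock equation, exchange term included, in three dimensions. The interaction has short range, and the external potential may have any finite number of bound states. We prove soliton resolution for all small trace-class data. Every solution is asymptotically a free wave plus either a stationary state of rank at least two, or a one-electron state, which may oscillate quasi-periodically forever. The hypotheses hold for an open dense set of potentials and interactions. We also show that a small stationary state of rank at least two is stable if and only if its occupation numbers do not increase with the energy. Because the exchange term cancels the self-interaction, the usual nonlinear Fermi Golden Rule fails identically for this equation. Our proof replaces it by a \textit{rank-one rigidity} estimate, obtained from a \textit{two-sided resolvent} and an \textit{expansion around the instantaneous mean field}.
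\end{abstract}

\tableofcontents

\section{Introduction}
We consider the Hartree--Fock equation for spinless fermions in an external potential $V$:
\begin{equation}\label{HF}
i\partial_t u=Hu+W[\gamma_u]u,\qquad u(0)=u_0\in L^2(\R^3;\ell^2),\qquad H=-\Delta+V .
\end{equation}
The components of $u$ are the orbitals, $\gamma_u(x,y)=u(x)\cdot\overline{u(y)}$ is the density matrix, and
\[
W[\gamma]f(x)=\int_{\R^3} w(x-y)\big(\gamma(y,y)f(x)-\gamma(x,y)f(y)\big)\,dy
\]
is the mean field, that is, the direct term minus the exchange term. Every nonnegative trace-class operator is of the form $\gamma_u$, and \eqref{HF} gives $i\partial_t\gamma=[H+W[\gamma],\gamma]$. By scaling, small data are equivalent to a weak interaction $w$. We denote the negative eigenvalues of $H$ by $\lambda_1<\dots<\lambda_n$ and the real normalized eigenfunctions by $\varphi_1,\dots,\varphi_n$.

When $w=0$, the bound part of $\gamma$ oscillates forever with the frequencies $\lambda_j-\lambda_k$. When $w\neq0$, these oscillations enter the mean field, whose harmonics can lift a bound particle into the continuum. This is the Auger effect. The problem is to decide which motions survive it. Some certainly do, since
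\begin{equation}\label{rankone}
\cN(u):=W[\gamma_u]u=0\qquad\text{whenever }\operatorname{rank}\gamma_u\le1 .
\end{equation}
So a single electron follows the linear flow.

The Cauchy problem was solved in the 1970s \cite{BDF,CG}, and ground states were constructed by Lieb and Simon \cite{LS}. Long time asymptotics are known when there are no bound states. See Mal\'ez\'e \cite{Mal} and Kawamoto--Lee--Yang--You \cite{KLYY} near the vacuum, where the cancellation between the direct and exchange terms also plays a role, and \cite{CDSM,NY} near homogeneous equilibria. Pusateri and Sigal \cite{PS} proved scattering for the related Kohn--Sham equation, and named external potentials and the stability of static solutions among the problems to be addressed. In the presence of bound states, Lenzmann and Lewin \cite{LL} conjectured that solutions of the Hartree equation of an atom converge weakly to the set of nonlinear bound states. They proved time-averaged bounds on the local mass, also for Hartree--Fock. We know of no result which identifies the final state of \eqref{HF} when $H$ has several eigenvalues.

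Much more is known for scalar equations. Sigal \cite{Sig} and Soffer--Weinstein \cite{SW99} showed that a nonlinear Fermi Golden Rule destroys periodic and quasi-periodic solutions. For the Klein--Gordon equation with many eigenvalues, Bambusi--Cuccagna \cite{BC} proved scattering and Lei--Liu--Yang \cite{LLY} found the decay rate. For the nonlinear Schr\"odinger equation, after \cite{TY,SW04}, Cuccagna and Maeda \cite{CM15,CM21} proved that every small solution selects one standing wave. Theirs is the result closest to ours. It assumes that every minimal resonant monomial radiates, and no such condition can hold for \eqref{HF}, by \eqref{rankone}.

In this paper we determine the asymptotic behavior of all small solutions of \eqref{HF} for generic short-range $V$ and $w$. The one-electron states are the only exception to relaxation: whenever more than one orbital remains bound, all oscillations die out.

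\subsection{Main Result}
Let $\mathscr W$ be the Fr\'echet space of real even functions $w$ with $\jp{x}^sw\in L^2$ for all $s$. It contains the Yukawa potentials.

\begin{assu}\label{assu}
(V1) $V$ is a real Schwartz function, and $0$ is neither an eigenvalue nor a resonance of $H$.\\
(V2) $H$ has $n\ge2$ negative eigenvalues, all simple. If $N$ is the least integer with $\lambda_1+N\min_l(\lambda_{l+1}-\lambda_l)>0$, then $\mu\cdot\lambda\ne0$ for all $\mu\in\mathbb Z^n$ with $0<|\mu|\le100N$.\\
(V3) $w\in\mathscr W$.\\
(V4) Assumption \ref{FGR} below holds.
\end{assu}

Fix $k<j$ and $l\ne j$. Put $\omega=\lambda_j-\lambda_k$ and $\tau_r=\lambda_l+r\omega$, and let $p\le N$ be the first index with $\tau_p>0$. With
\[
\cW f=W[\varphi_j\otimes\varphi_k]f=(w*\varphi_j\varphi_k)f-\varphi_j\,(w*\varphi_kf),
\]
define
\begin{equation}\label{chain}
a_0=\varphi_l,\qquad a_r=-(H-\tau_r)^{-1}\cW a_{r-1}\quad(1\le r<p),\qquad G_{jkl}=\cW a_{p-1}.
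\end{equation}
By (V2), $\tau_r$ with $1\le r<p$ is an eigenvalue only if $l=k$ and $r=1$. In that case $\tau_1=\lambda_j$, and we use the reduced resolvent. Let $\Pi(\tau)=(H-\tau-i0)^{-1}-(H-\tau+i0)^{-1}$ for $\tau>0$.

\begin{assu}[Auger Golden Rule]\label{FGR}
$\Pi(\tau_p)G_{jkl}\neq0$ for all $k<j$ and $l\neq j$.
\end{assu}
For $p=1$ this says that the classical Auger rate is not zero. For each small $\nu\in[0,\infty)^n$ there is a stationary state $\gamma_\nu\approx\sum\nu_l\,\varphi_l\otimes\varphi_l$ with occupation numbers $\nu_l$; see Lemma \ref{lem:stat}. We write $P_d$ for the projection onto the span of the $\varphi_l$, $P_c=1-P_d$, and $\mathfrak S^1$ for the trace class.

\begin{thm}\label{main}
Assume (V1)--(V4). There is $\epsilon_0>0$ with the following property. If $\|u_0\|_{L^2}=\epsilon\le\epsilon_0$, then there are $u_+\in L^2$ and a localized part $v$ such that
\[
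\|\jp{x}^2v\|_{L^\infty_{t,x}}+\|u-v\|_{L^2_tL^6_x}\lesssim\epsilon,\qquad
\lim_{t\to+\infty}\|u(t)-v(t)-e^{it\Delta}u_+\|_{L^2}=0 .
\]
Moreover, exactly one of the following holds as $t\to+\infty$.
\begin{enumerate}[(i)]
\item $\|\gamma_{v(t)}-\gamma_\nu\|_{\mathfrak S^1}\to0$ for some $\nu$ with at least two nonzero entries.
\item $\|\gamma_{v(t)}-e^{-itH}(\psi\otimes\bar\psi)e^{itH}\|_{\mathfrak S^1}\to0$ for some $\psi\in\operatorname{Ran}P_d$, possibly zero.
\end{enumerate}
\end{thm}

\begin{thm}\label{generic}
If $V\in C_c^\infty$ satisfies (V1)--(V2), then (V4) holds for an open dense set of $w\in\mathscr W$. Among all pairs $(V,w)\in\mathcal S(\R^3;\R)\times\mathscr W$ for which $H$ has at least two negative eigenvalues, those satisfying (V1)--(V4) form an open dense set.
\end{thm}

We call $\gamma_\nu$ \textit{stable} if $\sup_{t\ge0}\|\gamma(t)-\gamma_\nu\|_{\mathfrak S^1}\to0$ as $\gamma(0)$ tends to $\gamma_\nu$ in the energy norm $\|\jp\nabla\cdot\jp\nabla\|_{\mathfrak S^1}$ among operators unitarily equivalent to $\gamma_\nu$.

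\begin{thm}\label{stab}
Assume (V1)--(V4), and let $\nu$ be small with at least two nonzero entries. Then $\gamma_\nu$ is stable if and only if $\nu_1\ge\nu_2\ge\dots\ge\nu_n$.
\end{thm}

\begin{rem}
All the limits in (i) and (ii) are exact solutions, so neither alternative can be removed. The data need no decay or regularity and may have infinite rank.
\end{rem}
\begin{rem}
Let $\gamma(t)$ be a small solution that is almost periodic in $\mathfrak S^1$. Then $u_+=0$, and $\gamma(t)$ coincides with its almost periodic limit. Hence it is stationary or has rank one. In particular, the periodic Hartree--Fock orbits used to quantize collective motion \cite{LNP} do not exist in this regime for two or more particles.
\end{rem}
\begin{rem}
Theorem \ref{stab} is a dynamical Aufbau principle. For $2\le M\le n$ weakly interacting fermions, only the lowest of the $\binom nM$ stationary Slater determinants is stable. For $M=1$ all of them are stable, by \eqref{rankone}.
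\end{rem}
\begin{rem}
We do not treat unscreened Coulomb forces, large data, or degenerate eigenvalues such as those produced by spin. The conjecture of \cite{LL} itself is not addressed.
\end{rem}

\subsection{Obstacles, New Ideas and Outline of the Proof}

\subsubsection{A Degenerate Golden Rule}
The states that do not radiate form two families, the stationary states and the rank-one states, and these families intersect. We measure the distance to the first by the oscillation $\delta$ of $\gamma_v$, and the distance to the second by a number $\sigma$. The goal is
\[
\delta^{N+1}\sigma\in L^2_t .
\]
Many resonant monomials share the same frequency and cancel one another on the rank-one states. They cannot be controlled one at a time, so the errors of a standard normal form cannot be absorbed.

\subsubsection{The \textit{Two-Sided Resolvent}}
We use the retarded resolvent on incoming waves and the advanced resolvent on outgoing waves. The resulting operator preserves localization even at positive frequencies. It therefore puts all harmonics, resonant or not, into the localized part $v$. The ingredients are the microlocal resolvent estimates of Isozaki--Kitada \cite{IK} and the forward and backward Duhamel formulas used by Tao \cite{Tao} and Stewart--Soffer \cite{SS}. Conservation of mass then bounds the radiation emitted by $v$, and no sign has to be computed.

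\subsubsection{Expansion around the Instantaneous Mean Field}
Near each time we freeze the mean field and expand in powers of $\delta$. This is necessary because $\delta$ can be smaller than any power of $\epsilon$. Only finitely many narrow frequency bands appear, and they avoid the threshold of the continuous spectrum.

\subsubsection{Key Resonances and \textit{Rank-One Rigidity}}
As in \cite{LLY}, we iterate Duhamel's formula, isolate a few dominant resonances and treat the others as perturbations. Here the dominant ones come from the pair of levels $(j,k)$ with the largest coherence. The mean field of this pair does not act on the orbital $j$, but by (V4) it ionizes every other orbital. The resulting inequalities are triangular. They force all orbitals to be parallel in $\ell^2$, up to the size of the radiation.

\subsection{Structure of the Paper}
Section \ref{sec:pre} collects known facts. Section \ref{sec:loc} constructs the localized part, and Section \ref{sec:exp} expands it near a fixed time. The rigidity estimate is proved in Section \ref{sec:key}, and scattering in Section \ref{sec:glob}. Section \ref{sec:gen} proves Theorem \ref{generic}, and Section \ref{sec:final} proves Theorems \ref{main} and \ref{stab}.

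\subsection{Notations}
\begin{itemize}
\item Implicit constants may depend on $V$ and $w$, but not on $\epsilon$, on time or on the solution.
\item $D=i\partial_t$, so that $m(D)e^{-i\tau t}=m(\tau)e^{-i\tau t}$. The \textit{spectrum} of a function of $t$ is the support of its Fourier transform in this variable $\tau$.
\item $\jp{f,g}=\int f\bar g$ and $(f\otimes g)(x,y)=f(x)g(y)$. Operators act on $\ell^2$-valued functions componentwise.
\item $X_s$ is the space of continuous functions with norm $\sup\jp x^s|f(x)|$. We fix $s$ large, depending only on $N$ and $n$, and put $X=X_s$, $Y=X_{3s}$ and $\|f\|_Z=\|\jp x^{-s}f\|_{L^1}$. For kernels, $\|\gamma\|=\sup\jp x^s\jp y^s|\gamma(x,y)|$.
\item $e_1,\dots,e_n$ is the standard basis of $\mathbb Z^n$, $|\mu|=\sum|\mu_l|$ and $\|\mu\|=|\mu|/2$. We write $\mathbb Z^n_a=\{\mu:\sum\mu_l=a\}$.
\end{itemize}

\section{Preliminaries: Linear Estimates and Stationary States}\label{sec:pre}

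\subsection{Resolvent and Strichartz Estimates}
Let $R^\pm(\tau)=(H-\tau\mp i0)^{-1}P_c$ and $\Pi=R^+-R^-$. Thus $\Pi(\tau)=0$ for $\tau<0$, and
\[
R^\pm(D)S(t)=i\int_{\mp\infty}^te^{-i(t-t')H}P_cS(t')\,dt',\qquad
\Pi(D)S(t)=ie^{-itH}\int_\R e^{it'H}P_cS(t')\,dt' .
\]
The following facts hold under (V1). They extend to $\ell^2$-valued functions by Minkowski's inequality and duality.

\begin{lem}\label{lem:lin}
(a) \cite{JK} On $\R\setminus\{0\}$, $R^\pm(\tau)$ is a $C^m$ function with values in the bounded operators from $\jp x^{-m-1}L^2$ to $\jp x^{m+1}H^2$.

(b) \cite{JSS,KT} $R^\pm(D)$ is bounded from $L^1_tL^2_x+L^2_tL^{6/5}_x$ to $L^\infty_tL^2_x\cap L^2_tL^6_x$.

(c) \cite{RS} For $f\in P_cL^2$ there is $f_+\in L^2$ with $\|e^{-itH}f-e^{it\Delta}f_+\|_{L^2}\to0$ as $t\to+\infty$.
\end{lem}

\subsection{The Nonlinearity and the Cauchy Problem}
The inequalities of H\"older and Young give
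\begin{gather}
\|\cN(u)-\cN(v)\|_{L^{6/5}}\lesssim(\|u\|_{L^2}+\|v\|_{L^2})^2\|u-v\|_{L^6},\label{diff}\\
\|W[\gamma]f\|_Y\lesssim\|\gamma\|\|f\|_X,\qquad \|W[\gamma]f\|_{L^2}\lesssim\|\gamma\|_{\mathfrak S^1}\|f\|_{L^\infty},\label{Wbound}
\end{gather}
as well as $\|\cN(u)\|_{L^2}\lesssim\|u\|_{L^4}^2\|u\|_{L^2}$ and $\|\cN(u)\|_{L^1}\lesssim\|u\|_{L^2}^3$. By the usual Strichartz argument \cite{Caz}, small data have a unique global solution in $C_tL^2_x\cap L^{8/3}_{t,\rm loc}L^4_x$. On every unit interval $I$,
\[
\|u\|_{L^2(I;L^6)}+\|\cN(u)\|_{L^1(I;L^2)}\lesssim\epsilon .
\]
The Gram operator $\operatorname{Gr}(u)=(\jp{u_a,u_b})_{a,b}$ on $\ell^2$ is conserved. It has the same nonzero eigenvalues as $\gamma_u$. For $H^1$ data the energy $\mathcal E(\gamma)=\Tr H\gamma+\frac12\Tr W[\gamma]\gamma$ is conserved too, and $u$ stays bounded in $H^1$.

\subsection{Stationary States}
Let $\gamma$ be self-adjoint and small in $\mathfrak S^1$. By \eqref{Wbound}, $W[\gamma]$ is $H$-bounded with small norm. So the spectrum of $H+W[\gamma]$ below $\lambda_n/2$ consists of $n$ simple eigenvalues $E_l[\gamma]$ near $\lambda_l$. The eigenprojections $\pi_l[\gamma]$ depend analytically on $\gamma$.

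\begin{lem}\label{lem:stat}
For small $\nu\in[0,\infty)^n$, the equation $\gamma=\sum\nu_l\pi_l[\gamma]$ has a unique small solution $\gamma_\nu$. It is a stationary state, it depends smoothly on $\nu$, and
\begin{equation}\label{stat}
\|\gamma-\gamma_\nu\|_{\mathfrak S^1}\le2\Big\|\gamma-\sum\nu_l\pi_l[\gamma]\Big\|_{\mathfrak S^1}\ \text{ for small }\gamma,\qquad
\partial_{\nu_l}\mathcal E(\gamma_\nu)=E_l[\gamma_\nu]<0 .
\end{equation}
\end{lem}
\begin{proof}
The map $\gamma\mapsto\sum\nu_l\pi_l[\gamma]$ is a contraction with constant $O(|\nu|)$. The last identity follows from $d\mathcal E=\Tr(H+W[\gamma_\nu])\,d\gamma_\nu$ and $\Tr(H+W[\gamma_\nu])\,d\pi_l=0$.
\end{proof}

\section{Separation of the Localized Part}\label{sec:loc}

\subsection{The Two-Sided Resolvent}
Let $c_0=\min\{|\mu\cdot\lambda|:0<|\mu|\le100N\}$. Fix $\chi\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ for $c_0/2\le|\tau|\le100N|\lambda_1|$. Choose finitely many $\psi_a\in C_c^\infty(\R^3)$ and unit vectors $\mathbf n_a$ such that $\xi\cdot\mathbf n_a>0$ on $\operatorname{supp}\psi_a$, and such that $\psi=\sum\psi_a$ equals $1$ near $\{\xi:|\xi|^2\in\operatorname{supp}\chi\}$. Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and put $\vartheta_a=\vartheta(x\cdot\mathbf n_a)$. Define
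\[
\cP=\sum_a\vartheta_a\,\psi_a(-i\nabla),\qquad K(\tau)=P_c\big((1-\cP)R^+(\tau)+\cP R^-(\tau)\big),\qquad \cK=\chi K .
\]
The operator $\cP$ is bounded on every $L^q$, and $[H,\cP]$ is bounded on $Z$. For $\tau<0$ we have $K(\tau)=R^+(\tau)$. In general $K=R^+-P_c\cP\Pi$, and hence
\begin{equation}\label{HK}
(H-\tau)K(\tau)=P_c-P_c[H,\cP]\Pi(\tau).
\end{equation}

\begin{lem}\label{lem:K}
For all $m,s'\ge0$ we have $\|\partial_\tau^m\cK(\tau)f\|_{X_{s'}}\lesssim\|f\|_{X_{s'+m+6}}$. The convolution kernels of $\cK(D):Y\to X$ and $(\chi\Pi)(D):Y\to Z$ are $O(\jp t^{5-s})$. Moreover $(\cP-\psi(-i\nabla))e^{it\Delta}\to0$ strongly in $L^2$ as $t\to+\infty$.
\end{lem}
\begin{proof}
Write $R^\pm f=R_0^\pm f^\pm$, where $R_0^\pm$ is the free resolvent and $f^\pm=P_cf-VR^\pm f$. By Lemma \ref{lem:lin}(a), the $\tau$-derivatives of $f^\pm$ up to order $m$ are bounded in $X_{s'+m+6}$ by the norm of $f$. The operators $R_0(\tau)$ for $\tau<0$, and $(1-\psi)R_0(\tau)$ for $\tau\in\operatorname{supp}\chi$, are convolutions with integrable, rapidly decaying kernels that depend smoothly on $\tau$. It remains to treat
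\[
(1-\vartheta_a)\psi_aR_0^+(\tau)=i\int_0^\infty e^{i\tau t}(1-\vartheta_a)\psi_ae^{it\Delta}\,dt
\]
and $\vartheta_a\psi_aR_0^-(\tau)$, which is symmetric to it. If $t\ge0$, $x\cdot\mathbf n_a\le1$ and $\xi\in\operatorname{supp}\psi_a$, then $|x-2t\xi|\ge c(t+|x|)-C$. By non-stationary phase, the kernel of $(1-\vartheta_a)\psi_ae^{it\Delta}$ is $O(\jp{t+|x|}^{-M}\jp y^M)$ for every $M$. Taking $M=s'+m+2$ gives the first claim, and the same kernel bound gives the last one. The second claim follows from the first and from Lemma \ref{lem:lin}(a), by integration by parts in $\tau$.
\end{proof}

\subsection{The Localized Part and Its Defect}
For $1\le T<\infty$, let $\theta_T(t)$ be a smooth cutoff equal to $1$ on $[-T,T]$ and supported in $[-T-1,T+1]$, with derivative bounded uniformly in $T$. Put $u_T=\theta_Tu$ and $u_\infty=u$. Then
\begin{equation}\label{uT}
(D-H)u_T=\cN(u_T)+r_T,\qquad\|r_T\|_{L^1_tL^2_x}+\|P_dr_T\|_{(L^2\cap L^\infty)_tL^2_x}\lesssim\epsilon,
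\end{equation}
where $r_T=i\theta_T'u+(\theta_T-\theta_T^3)\cN(u)$ and $r_\infty=0$. We define $v=v_T$ by
\begin{equation}\label{vdef}
v=P_du_T-\cK(D)\cN(v).
\end{equation}
By Lemma \ref{lem:K} and \eqref{Wbound}, the right side preserves a ball of radius $C\epsilon$ in $C_b(\R;X)$. On this ball it has Lipschitz constant $O(\epsilon^2)$ for each of the norms $\sup_t\jp t^m\|\cdot\|_X$, $m=0,\pm2$. So $v$ exists and $\|v(t)\|_X\lesssim\epsilon$. Also $\|v_T(t)\|_X\le C_T\jp t^{-2}$ for $T<\infty$, and $\sup_t\jp t^{-2}\|v_T-v_\infty\|_X\to0$ as $T\to\infty$.

By \eqref{HK}, $v$ solves \eqref{HF} up to a defect $h$:
\begin{gather}
(D-H)v=\cN(v)+h,\label{veq}\\
h=P_d\big(\cN(u_T)-\cN(v)+r_T\big)-P_c(1-\chi(D))\cN(v)-P_c[H,\cP](\chi\Pi)(D)\cN(v).\nonumber
\end{gather}
We measure the defect by
\[
F(t)=\|P_dh\|_{L^2}+\|(1-\chi(D))\cN(v)\|_Y+\|(\chi\Pi)(D)\cN(v)\|_Z .
\]
Then $\|h(t)\|_Z\lesssim F(t)\lesssim\epsilon$.

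\section{Expansion around the Instantaneous Mean Field}\label{sec:exp}
In this section and the next, $T\in[1,\infty]$ is arbitrary, $\gamma=\gamma_v$ and $W=W[\gamma]$. For an orthogonal projection of $\ell^2$, we write $v^\perp$ for the image of $v$. Define
\[
\delta(t)=\sup_{|t'-t|\le1}\|\gamma(t')-\gamma(t)\|,\qquad \sigma(t)=\min\|v^\perp(t)\|_{L^2},
\]
where the minimum is over projections of corank one. Thus $\sigma^2$ is the sum of all eigenvalues of $\gamma$ except the largest. Put
\[
\delta_*(t_0)=\sup_t\frac{\delta(t)}{\jp{t-t_0}^{2}}\lesssim\epsilon^2,\qquad F_*(t_0)=\int_\R\frac{F(t)\,dt}{\jp{t-t_0}^{2}}\lesssim\epsilon .
\]
We fix $t_0$, translate it to $0$, and write $\delta_*$, $F_*$, $\sigma$ for the values at $0$. We also set
\[
d=\delta_*+(\epsilon F_*)^{1/(N+1)}\lesssim1 .
\]

We write $a=\cO(\rho)$ if the norm of $a(t)$ is at most $C\rho\jp t^m$. The norm is that of $X$ for orbitals, that of $Y$ for products $W[\cdot]f$, and $\|\cdot\|$ for kernels. The exponent $m$ increases only finitely many times below, and stays bounded in terms of $N$ and $n$. We take $s$ much larger than this bound.

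A \textit{multiplier} is a convolution in $t$ with an operator-valued measure $\mathsf m$ such that $\int(1+|t|)^{s/2}\,d\|\mathsf m\|<\infty$. This integral is a Banach algebra norm. Multipliers preserve $\cO(\rho)$ and do not enlarge spectra.

\subsection{Control of the Orthogonal Component}
\begin{lem}\label{lem:perp}
For every orthogonal projection of $\ell^2$,
\[
\|v^\perp(t)\|_X\lesssim\jp t^2\big(\|v^\perp(0)\|_{L^2}+F_*\big).
\]
In particular $\sigma(t)\lesssim\jp t^2(\sigma+F_*)$.
\end{lem}
\begin{proof}
Let $S=\sup_t\jp t^{-2}\|v^\perp(t)\|_X$. By \eqref{vdef}, $v^\perp=P_dv^\perp-\cK(D)(Wv^\perp)$. Since $\|W\|_{X\to Y}\lesssim\epsilon^2$, this gives $S\lesssim\sup_t\jp t^{-2}\|v^\perp(t)\|_{L^2}$. Since $H+W$ is symmetric, \eqref{veq} gives $|\frac d{dt}\|v^\perp\|_{L^2}^2|\lesssim F\|v^\perp\|_X$. (The term $\jp{\Delta v^\perp,v^\perp}$ is real by mollification, as $v\in X$ and $\Delta v\in Z$.) Hence
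\[
\|v^\perp(t)\|_{L^2}^2\le\|v^\perp(0)\|_{L^2}^2+C\jp t^4SF_*,
\]
and so $S^2\lesssim\|v^\perp(0)\|_{L^2}^2+SF_*$.
\end{proof}

\subsection{The Frozen Equation}
Put $W_*=W[\gamma(0)]$, $\tilde\gamma=\gamma-\gamma(0)$ and $\tilde W=W[\tilde\gamma]$. Then $\tilde\gamma=\cO(\delta_*)$. Let $\Phi_l$ be normalized eigenfunctions of $H+W_*$, with eigenvalues $E_l=E_l[\gamma(0)]$. They satisfy
\begin{equation}\label{Phi}
P_c\Phi_l=-\cK(E_l)W_*\Phi_l,\qquad\|\Phi_l-\varphi_l\|_X+|E_l-\lambda_l|\lesssim\epsilon^2 .
\end{equation}
Define
\[
\Psi_l^0=e^{-iE_lt}\Phi_l,\qquad\zeta_l=\jp{v(0),\Phi_l}\in\ell^2,\qquad\Gamma_{ll'}=\zeta_l\cdot\overline{\zeta_{l'}} .
\]
Fix a small $c>0$, and take $\epsilon^2\ll c$. Let $\beta\in C_c^\infty((-c,c))$ equal $1$ near $0$.

For $\mu\in\mathbb Z^n$, we write $a=\cO_\mu(\rho)$ if $a=\cO(\rho)$ and the spectrum of $a$ lies within $C'c$ of $\mu\cdot\lambda$. The constant $C'$ increases only when we form products, so it is bounded in terms of $N$ and $n$. We choose $c$ so that always $C'c<c_0/10$.

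\begin{lem}\label{lem:frozen}
There is a linear operator $\cG=\cG'+\cG''$, acting on scalar functions, such that
\begin{equation}\label{frozen}
v=\sum_l\Psi_l^0\zeta_l+\cG(\tilde Wv)+\cO(F_*).
\end{equation}
Here $\cG'$ is a multiplier from $Y$ to $X$ which differs by $O(\epsilon^2)$ from
\[
-\cK(D)+\sum_l\Phi_l\,\frac{1-\beta(D-E_l)}{D-E_l}\jp{\,\cdot\,,\Phi_l}.
\]
If $S=\cO(\rho)$, then $\cG''S=\sum_l\Phi_lb_l(t)$ with scalar functions $b_l=\cO_{e_l}(\rho)$.
\end{lem}
\begin{proof}
Let $S=\tilde Wv$, $z_l=\jp{v,\Phi_l}$ and $b=v-\sum z_l\Phi_l$. By \eqref{veq}, $(D-E_l)z_l=\jp{S+h,\Phi_l}$. Therefore
\begin{equation}\label{zl}
z_l=e^{-iE_lt}\zeta_l-i\int_0^te^{-iE_l(t-t')}\jp{S(t'),\Phi_l}\,dt'+\cO(F_*).
\end{equation}
Insert $v=\sum z_l\Phi_l+b$ in $P_cv=-\cK(D)(W_*v+S)$ and use \eqref{Phi}. This gives
\[
P_cb+\cK(D)W_*b=-\cK(D)S-\sum_l\cK_l(D)\big(W_*\Phi_l\,\jp{S+h,\Phi_l}\big),
\]
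where $\cK_l(\tau)=(\cK(\tau)-\cK(E_l))/(\tau-E_l)$. The kernel of $\cK_l(D)$ is $O(\jp t^{6-s})$.

Since $b$ is orthogonal to all $\Phi_l$, we have $P_cb=b-(P_d-\sum\pi_l[\gamma(0)])b$. So the left side is $(1+\mathcal B_1)b$, where $\mathcal B_1$ is a multiplier of norm $O(\epsilon^2)$. A Neumann series gives
\[
b=-\cK(D)S+\mathcal B_2S+\cO(F_*),
\]
with another multiplier $\mathcal B_2$ of norm $O(\epsilon^2)$. Finally, subtract $\frac{1-\beta(D-E_l)}{D-E_l}\jp{S,\Phi_l}$ from the integral term in \eqref{zl}. The difference $b_l$ solves $(D-E_l)b_l=\beta(D-E_l)\jp{S,\Phi_l}$, so its spectrum lies within $c$ of $E_l$.
\end{proof}

By \eqref{frozen},
\[
\gamma(t)=\sum_{l,l'}\Gamma_{ll'}e^{-i(E_l-E_{l'})t}\,\Phi_l\otimes\overline{\Phi_{l'}}+\cO(\epsilon^2\delta_*+\epsilon F_*).
\]
Comparing the times $0$ and $t$ for $|t|\le1$, we obtain
\begin{equation}\label{off}
\max_{l\ne l'}|\Gamma_{ll'}|\lesssim\delta_*+\epsilon F_*\lesssim d,\qquad
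\delta(0)\lesssim\max_{l\ne l'}|\Gamma_{ll'}|+\epsilon^2\delta_*+\epsilon F_* .
\end{equation}
Now put $\Psi_l=\sum_{r=0}^N(\cG\tilde W)^r\Psi_l^0$. Iterating \eqref{frozen} and using Lemma \ref{lem:perp}, we get
\begin{equation}\label{rep}
v^\perp=\sum_l\Psi_l\zeta_l^\perp+\cO\big(d^{N+1}\|v^\perp(0)\|_{L^2}+F_*\big)
\end{equation}
for every projection, including the identity. Since $\epsilon F_*\le d^{N+1}$, it follows that
\begin{equation}\label{gammarep}
\gamma=\sum_{l,l'}\Gamma_{ll'}\,\Psi_l\otimes\overline{\Psi_{l'}}+\cO(d^{N+1}).
\end{equation}

\subsection{Frequency Bands}
Let $\cA$ and $\cA_l$ be the classes of functions of the respective forms
\[
\sum_{\mu\in\mathbb Z^n_0,\ \|\mu\|\le N}\cO_\mu\big(d^{\max(1,\|\mu\|)}\big),\qquad
\sum_{\mu\in\mathbb Z^n_1,\ \|\mu-e_l\|\le N}\cO_\mu\big(d^{\max(1,\|\mu-e_l\|)}\big).
\]

\begin{prop}\label{prop:band}
$\tilde\gamma\in\cA+\cO(d^{N+1})$ and $\Psi_l\in\Psi_l^0+\cA_l+\cO(d^{N+1})$.
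\end{prop}
\begin{proof}
We show by induction on $0\le r\le N$ that $\tilde\gamma=\gamma^\flat+\gamma^\sharp$ with $\gamma^\flat\in\cA$ and $\gamma^\sharp=\cO(d^{r+1})$. For $r=0$ take $\gamma^\flat=0$.

Assume the claim for some $r<N$. Under products, the indices $\mu$ add, and so do the exponents of $d$. Also $\cG'$ preserves bands, and $\cG''$ maps $\cO(d)$ into $\cA_l$ because $\|e_{l'}-e_l\|\le1$. By the triangle inequality for $\|\cdot\|$,
\begin{equation}\label{Psiexp}
\Psi_l\in\Psi_l^0+\cG'\big(W[\gamma^\sharp]\Psi_l^0\big)+\cA_l+\cO(d^{r+2}).
\end{equation}
Insert this in \eqref{gammarep}. The off-diagonal $\Gamma_{ll'}$ are $O(d)$ by \eqref{off}. The constant $\sum\Gamma_{ll}\Phi_l\otimes\overline{\Phi_l}-\gamma(0)$ is also $O(d)$. We find
\[
\gamma^\sharp-\mathcal L\gamma^\sharp\in\cA+\cO(d^{r+2}),
\]
where
\[
\mathcal Lg=\sum_l\Gamma_{ll}\Big(\cG'(W[g]\Psi_l^0)\otimes\overline{\Psi_l^0}+\Psi_l^0\otimes\overline{\cG'(W[g]\Psi_l^0)}\Big).
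\]
The phases $e^{\mp iE_lt}$ cancel in each term. So $\mathcal L$ is a real-linear multiplier of norm $O(\epsilon^2)$, and $(1-\mathcal L)^{-1}$ is a real-linear multiplier too. Such a multiplier maps $\cO_\mu(\rho)$ into $\cO_\mu(\rho)+\cO_{-\mu}(\rho)$, and hence preserves $\cA$. This proves the claim for $r+1$.

The statement on $\Psi_l$ follows from the case $r=N$, by the argument that gave \eqref{Psiexp}.
\end{proof}

\begin{prop}\label{prop:gap}
$\|(1-\chi(D))\cN(v)(0)\|_Y\lesssim\epsilon^2(\delta_*^{N+1}\sigma+F_*)$.
\end{prop}
\begin{proof}
Choose the projection that attains $\sigma$. By \eqref{rankone}, $\cN(v)=\cN(v)-\cN(v-v^\perp)$. This is a sum of trilinear terms in $v$ and $v^\perp$, each containing $v^\perp$. We have $v=\cO(\epsilon)$ and $v^\perp=\cO(\sigma+F_*)$.

By \eqref{rep} and Proposition \ref{prop:band}, each factor can be replaced by a finite sum of bands. The total error is $\cO(\epsilon^2d^{N+1}\sigma+\epsilon^2F_*)$. The remaining terms have spectrum within $c_0/10$ of numbers $\mu\cdot\lambda$ with $\mu\in\mathbb Z^n_1$ and $|\mu|\le6N+3$. There $\chi=1$, by (V2). Finally $d^{N+1}\sigma\lesssim\delta_*^{N+1}\sigma+F_*$.
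\end{proof}

\section{Key Resonances and Rank-One Rigidity}\label{sec:key}
The next estimate is the core of the paper.

\begin{prop}\label{prop:rigid}
For every $t_0$ we have $\delta_*(t_0)^{N+1}\sigma(t_0)\lesssim F_*(t_0)$.
\end{prop}

We first consider a time, translated to $0$, at which
\begin{equation}\label{good}
0<\delta_*\le4\delta(0),\qquad\epsilon F_*\le\delta_*^{N+1}.
\end{equation}
Then $d\approx\delta_*\lesssim\epsilon^2$. Choose $k<j$ such that $y=\Gamma_{jk}$ is a largest off-diagonal entry. By \eqref{off}, $|y|\approx d$.

Let $[\,\cdot\,]_\mu$ be a smooth frequency cutoff, equal to $1$ within $c_0/5$ of $\mu\cdot\lambda$ and to $0$ beyond distance $c_0/2$, and symmetric about $\mu\cdot\lambda$. By (V2), it selects the band $\mu$ among all the bands that occur. Put $\alpha=e_j-e_k$, and for $|r|\le N$ set
\[
g_r=[\tilde\gamma]_{r\alpha}=\cO(d^{|r|}),\qquad\psi_{l,r}=[\Psi_l]_{e_l+r\alpha}=\cO(d^{|r|}).
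\]
Then $g_{-r}$ is the adjoint kernel of $g_r$, and $\psi_{l,0}=e^{-i\lambda_lt}\varphi_l+\cO(\epsilon^2)$.

\begin{lem}\label{lem:harm}
Assume \eqref{good}. For $l\neq j$, with $p$, $\tau_p$ and $G_{jkl}$ as in \eqref{chain},
\[
[W\Psi_l]_{e_l+p\alpha}=y^pe^{-i\tau_pt}G_{jkl}+\cO(\epsilon^2d^p).
\]
\end{lem}
\begin{proof}
\textbf{(Step 1: three identities.)} Suppose $\mu+\mu'=r\alpha$ with $\mu,\mu'\in\mathbb Z_0^n$ and $r\geq0$. Then $\|\mu\|+\|\mu'\|\ge r$, with equality only if $\mu$ and $\mu'$ are nonnegative multiples of $\alpha$. So Proposition \ref{prop:band} gives, for $1\le r\le N$,
\begin{equation}\label{id1}
[\tilde W\Psi_l]_{e_l\pm r\alpha}=\sum_{q=1}^rW[g_{\pm q}]\psi_{l,\pm(r-q)}+\cO(\epsilon^2d^r).
\end{equation}
The same holds with $W$ in place of $\tilde W$, since $W_*=O(\epsilon^2)$.

Next we take the band $r\alpha$ of \eqref{gammarep}. The diagonal terms contribute $\cO(\epsilon^2d^r)$. An off-diagonal term with $(l,l')\neq(j,k)$ contributes $\cO(d^{r+1})$, because $\|r\alpha-e_l+e_{l'}\|\ge r$. Hence
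\begin{equation}\label{id2}
g_r=y\sum_{q=0}^{r-1}\psi_{j,q}\otimes\overline{\psi_{k,-(r-1-q)}}+\cO(\epsilon^2d^r).
\end{equation}

Finally, $\Psi_l=\Psi_l^0+\cG\tilde W\Psi_l+\cO(d^{N+1})$. If $e_l\pm r\alpha$ is not one of the $e_{l'}$, this gives
\begin{equation}\label{id3}
\psi_{l,\pm r}=\cG'[\tilde W\Psi_l]_{e_l\pm r\alpha}+\cO(d^{N+1}).
\end{equation}
The exceptions are $\psi_{j,-1}$, which we do not need, and $\psi_{k,1}$. For the latter, $\cG''$ adds a term $\Phi_jb(t)$ with scalar $b=\cO(d)$.

\textbf{(Step 2: the mean field has no higher harmonics at leading order.)} By \eqref{id2},
\[
g_1=ye^{-i\omega t}\varphi_j\otimes\varphi_k+\cO(\epsilon^2d).
\]
The exchange term gives $W[\varphi_j\otimes\varphi_k]\varphi_j=0$ and $W[\varphi_k\otimes\varphi_j]\varphi_k=0$. So $\psi_{j,1}$ and $\psi_{k,-1}$ are $\cO(\epsilon^2d)$, by \eqref{id1} and \eqref{id3}.

Let $2\le r\le N$, and suppose that $\psi_{j,q}$ and $\psi_{k,-q}$ are $\cO(\epsilon^2d^q)$ for $1\le q<r$. Then \eqref{id2} gives $g_q=\cO(\epsilon^2d^q)$ for $2\le q\le r$. In turn, \eqref{id1} and \eqref{id3} show that $\psi_{j,r}$ and $\psi_{k,-r}$ are $\cO(\epsilon^2d^r)$. By induction, $g_r=\cO(\epsilon^2d^r)$ for $2\le r\le N$. Thus \eqref{id1} reduces to
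\begin{equation}\label{id4}
[\tilde W\Psi_l]_{e_l+r\alpha}=ye^{-i\omega t}\,\cW\psi_{l,r-1}+\cO(\epsilon^2d^r).
\end{equation}

\textbf{(Step 3: the Auger chain.)} For $1\le r<p$, Lemma \ref{lem:frozen} shows that the symbol of $\cG'$ at $\tau_r$ is $-(H-\tau_r)^{-1}+O(\epsilon^2)$. The resolvent is the reduced one if $\tau_r=\lambda_j$. By \eqref{id3}, \eqref{id4} and induction,
\[
\psi_{l,r}=y^re^{-i\tau_rt}a_r+\cO(\epsilon^2d^r),\qquad0\le r<p,
\]
apart from the extra term $\varphi_jb(t)$ in $\psi_{k,1}$. That term is annihilated by $\cW$. Now apply \eqref{id4} with $r=p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
\textbf{(Step 1: times satisfying \eqref{good}.)} Let $\perp$ be the projection onto the orthogonal complement of $\zeta_j$, and let $\varsigma=\max_l|\zeta_l^\perp|$. Evaluating \eqref{rep} at $t=0$ gives
\[
\sigma\le\|v^\perp(0)\|_{L^2}\lesssim\varsigma+F_* .
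\]
Since $\zeta_j^\perp=0$, \eqref{rep} also gives
\[
\cN(v)^\perp=Wv^\perp=\sum_{l'\ne j}W\Psi_{l'}\,\zeta_{l'}^\perp+\cO(d^{N+1}\varsigma+F_*).
\]
Fix $l\ne j$ and put $\mu=e_l+p\alpha$. Apply $[\,\cdot\,]_\mu$ and $(\chi\Pi)(D)$, and take the $Z$ norm at $t=0$. By the definition of $F$, the left side is $O(F_*)$.

On the right, the term $l'=l$ is $y^p\,\Pi(\tau_p)G_{jkl}\,\zeta_l^\perp+O(\epsilon^2d^p\varsigma)$, by Lemma \ref{lem:harm}. For $l'\notin\{j,l\}$,
\[
\|\mu-e_{l'}\|=\begin{cases}p+1&\text{if }l\ne k,\\ p&\text{if }l=k.\end{cases}
\]
By Proposition \ref{prop:band}, the term $l'$ is $O(d^{\|\mu-e_{l'}\|}|\zeta_{l'}^\perp|)$. We now use (V4) and $|y|\approx d$, and divide by $d^p\geq d^N$. The result is the triangular system
\begin{align*}
|\zeta_l^\perp|&\lesssim\epsilon^2\varsigma+d^{-N}F_*\qquad(l\neq j,k),\\
|\zeta_k^\perp|&\lesssim\epsilon^2\varsigma+d^{-N}F_*+\max_{l\ne k}|\zeta_l^\perp| .
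\end{align*}
For small $\epsilon$ it yields $d^N\varsigma\lesssim F_*$. Hence $\delta_*^{N+1}\sigma\lesssim F_*$.

If the second condition in \eqref{good} fails, the same inequality is trivial. So it holds whenever $\delta_*\le4\delta(0)$.

\textbf{(Step 2: arbitrary times.)} We may assume $\delta_*(t_0)>0$. Choose $t_1$ with $\delta(t_1)\ge\frac12L\,\delta_*(t_0)$, where $L=\jp{t_1-t_0}^2$. Since $\jp{a+b}^2\le2\jp a^2\jp b^2$,
\[
\delta_*(t_1)\le2L\,\delta_*(t_0)\le4\delta(t_1),\qquad F_*(t_1)\le2L\,F_*(t_0).
\]
So Step 1 applies at $t_1$. By Lemma \ref{lem:perp}, $\sigma(t_0)\lesssim L(\sigma(t_1)+F_*(t_1))$. Therefore
\[
\delta_*(t_0)^{N+1}\sigma(t_0)\lesssim L^{-N}\delta(t_1)^{N+1}\big(\sigma(t_1)+F_*(t_1)\big)\lesssim L^{-N}F_*(t_1)\lesssim F_*(t_0).\qedhere
\]
\end{proof}

\section{Global Estimates and Scattering of the Radiation}\label{sec:glob}

\begin{prop}\label{prop:glob}
Let $v=v_\infty$ and $\eta=u-v$. Then $\|\eta\|_{L^2_tL^6_x}+\|F\|_{L^2_t}\lesssim\epsilon$. Moreover there is $u_+\in L^2$ with $\|\eta(t)-e^{it\Delta}u_+\|_{L^2}\to0$ as $t\to+\infty$.
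\end{prop}
\begin{proof}
First let $T<\infty$ and $\eta_T=u_T-v_T$. All the norms below are then finite. Since $u_T$ has compact support in time, \eqref{uT} gives
\[
P_cu_T=-R^\pm(D)\big(\cN(u_T)+r_T\big)
\]
for both signs. Put
\[
S_T=\cN(u_T)-\cN(v_T)+(1-\chi(D))\cN(v_T)+r_T .
\]
Comparing with \eqref{vdef}, we obtain
\[
\eta_T=-K(D)S_T,\qquad(\chi\Pi)(D)\cN(v_T)=-\Pi(D)S_T .
\]
By Lemma \ref{lem:lin}(b), \eqref{diff} and \eqref{uT},
\[
\|\eta_T\|_{L^2L^6}+\|F\|_{L^2}\lesssim\epsilon+\epsilon^2\|\eta_T\|_{L^2L^6}+\|(1-\chi(D))\cN(v_T)\|_{L^2Y}.
\]
By Propositions \ref{prop:gap} and \ref{prop:rigid}, the last term is $\lesssim\epsilon^2\|F_*\|_{L^2}\lesssim\epsilon^2\|F\|_{L^2}$. So the left side is $O(\epsilon)$ uniformly in $T$. Fatou's lemma gives the same bound for $T=\infty$.

Next, $\eta_T=-R^+(D)S_T+P_c\cP e^{-itH}f_T$, where $f_T=i\int e^{it'H}P_cS_T\,dt'$ has $L^2$ norm $O(\epsilon)$. Let $f$ be a weak limit point of $f_T$. Then $U=\eta-P_c\cP e^{-itH}f$ belongs to $C_t(P_cL^2)$ and solves $(D-H)U=P_cS_\infty$, with $S_\infty\in L^2L^{6/5}$. By Lemma \ref{lem:lin}(b), $e^{itH}U(t)$ converges in $L^2$. By Lemma \ref{lem:lin}(c), $U$ is asymptotic to a free wave. By Lemmas \ref{lem:lin}(c) and \ref{lem:K}, $P_c\cP e^{-itH}f$ is asymptotic to $e^{it\Delta}\psi(-i\nabla)f_+$.
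\end{proof}

\section{Genericity of the Golden Rule}\label{sec:gen}
In this section $V\in C_c^\infty$ satisfies (V1)--(V2), the indices $j,k,l$ are fixed, and $w\in C_c^\infty$ is real and even. Put $\kappa_m=\sqrt{-\lambda_m}$, so that $\kappa_k>\kappa_j$. For $r<p$ put $\varkappa_r=\sqrt{-\tau_r}$, which decreases with $r$.

\subsection{Far-Field Patterns}
We use the Green function $e^{-\kappa|x|}/(4\pi|x|)$. For a unit vector $\theta$, as $\rho\to\infty$,
\[
\varphi_j(x+\rho\theta)=\rho^{-1}e^{-\kappa_j\rho}\big(B(\theta)e^{-\kappa_j\theta\cdot x}+o(1)\big),
\]
with $B$ real analytic. The pattern $B$ is not identically zero. Otherwise an expansion in spherical harmonics would show that $\varphi_j$ has compact support, contradicting unique continuation. The same holds for every $\varphi_m$.

The operator $\cW$ increases the exponential decay rate by $\kappa_j+\kappa_k$. So by induction,
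\[
|a_r(x)|\lesssim E_r(|x|),\qquad a_r(x+\rho\theta)=E_r(\rho)\big(A_r(\theta)e^{-\varkappa_r\theta\cdot x}+o(1)\big),
\]
with $A_r$ real analytic. Here $E_r(\rho)=\jp\rho^{-1}e^{-\varkappa_r\rho}$, except when $\tau_r=\lambda_j$.

In the exceptional case $l=k$, $r=1$, we have $(H-\lambda_j)a_1=-\cW\varphi_k+c_1\varphi_j$, where
\[
c_1=\jp{\cW\varphi_k,\varphi_j}=-\frac12\iint w(x-y)\big(\varphi_j(x)\varphi_k(y)-\varphi_k(x)\varphi_j(y)\big)^2dx\,dy .
\]
The convolution square of the Green function is $e^{-\kappa|x|}/(8\pi\kappa)$. Hence in this case
\begin{equation}\label{exc}
E_1(\rho)=e^{-\kappa_j\rho},\qquad A_1=\frac{c_1}{2\kappa_j}B .
\end{equation}

For $0\le r<p$, consider the statement
\begin{quote}
$(\mathrm I_r)$: for some $w$, we have $a_r\not\equiv0$ if $\tau_r<\lambda_j$, and $A_r\not\equiv0$ if $\tau_r\ge\lambda_j$.
\end{quote}
Statement $(\mathrm I_0)$ is true, since $a_0=\varphi_l$.

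\subsection{Adding a Distant Bump to the Interaction}
Let $\Sigma$ be a sphere centered at $0$, either in $i\R^3$, or in $\R^3$ with radius less than $\kappa_j$. Assume that $\tau=-\xi\cdot\xi$, for $\xi\in\Sigma$, is not an eigenvalue of $H$. Put
\[
\phi_\xi=e^{\xi\cdot x}-(H-\tau-i0)^{-1}(Ve^{\xi\cdot x}).
\]
The second term is bounded and tends to $0$ at infinity.

\begin{lem}\label{lem:bump}
If $(\mathrm I_r)$ holds, then $\int\phi_\xi\,\cW a_r\,dx\ne0$ for some $w$ and some $\xi\in\Sigma$.
\end{lem}
\begin{proof}
Let $w^0$ be given by $(\mathrm I_r)$, with associated $\cW^0$ and $a_m$. Fix an even $\varrho\in C_c^\infty$, not zero. Put $w^\rho=\varrho(\cdot-\rho\theta)+\varrho(\cdot+\rho\theta)$, with associated operator $\cW^\rho$. By \eqref{chain}, the derivative of $\int\phi_\xi\cW a_r$ at $w^0$ in the direction $w^\rho$ is
\begin{equation}\label{der}
\int\phi_\xi\,\cW^\rho a_r+\sum_{m<r}\int\phi^{(m)}\cW^\rho a_m .
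\end{equation}
The functions $\phi^{(m)}$ are obtained from $\phi_\xi$ by applying the transpose of $\cW^0$ and the resolvents in turn. The transpose maps $\phi_\xi$ to an exponentially decaying function, because $|\operatorname{Re}\xi|<\kappa_j$. So the $\phi^{(m)}$ lie in $H^2$ and tend to $0$ at infinity. They do not depend on $\rho$.

For any $\phi$ and $a$, the integral $\int\phi\,\cW^\rho a$ equals
\[
\sum_\pm\int\phi(x\pm\rho\theta)\Big(a(x\pm\rho\theta)\,(\varrho*\varphi_j\varphi_k)(x)-\varphi_j(x\pm\rho\theta)\,(\varrho*\varphi_ka)(x)\Big)dx .
\]
Let $E=E_r$ if $\tau_r\ge\lambda_j$, and $E(\rho)=\jp\rho^{-1}e^{-\kappa_j\rho}$ otherwise. Its exponential rate is $\kappa=\min(\varkappa_r,\kappa_j)$. The functions $\varphi_j,a_0,\dots,a_r$ are all $O(E(|x|))$. Therefore the large bracket is $O(E(\rho)\jp xe^{-\kappa_k|x|})$.

Since $|\operatorname{Re}\xi|<\kappa_k$, dominated convergence applies. It shows that \eqref{der} equals
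\begin{equation}\label{der2}
E(\rho)\Big(\sum_\pm e^{\pm\rho\,\xi\cdot\theta}\big(b(\xi,\pm\theta)+o(1)\big)+o(1)\Big),
\end{equation}
where, with the notation $\tilde f(z)=\int e^{z\cdot x}(\varrho*f)(x)\,dx$,
\[
b(\xi,\theta)=\begin{cases}A_r(\theta)\,\widetilde{\varphi_j\varphi_k}(\xi-\kappa\theta)&\text{if }\tau_r\ge\lambda_j,\\[2pt]
-B(\theta)\,\widetilde{\varphi_ka_r}(\xi-\kappa\theta)&\text{if }\tau_r<\lambda_j.\end{cases}
\]
The transform that appears is holomorphic in the tube $|\operatorname{Re}z|<\kappa_k+\kappa$. It is not identically zero, because $\varphi_k$ vanishes on no open set. At points where $\xi$ is not a multiple of $\theta$, the differential of $(\xi,\theta)\mapsto\xi-\kappa\theta$ spans $\mathbb C^3$ over $\mathbb C$. So the image of this map is a uniqueness set for holomorphic functions.

Thus $b$ is real analytic and not identically zero on the connected manifold $\Sigma\times S^2$. We can choose $(\xi,\theta)$ with $\xi\cdot\theta\ne0$ and $b(\xi,\theta)b(\xi,-\theta)\neq0$. Then \eqref{der2} is nonzero for some large $\rho$. So $\int\phi_\xi\cW a_r$ is not identically zero as a function of $w$.
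\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Assume $(\mathrm I_r)$, with $r+1<p$. We prove $(\mathrm I_{r+1})$ in three cases.
\begin{itemize}
\item If $\tau_{r+1}<\lambda_j$, Lemma \ref{lem:bump} with any imaginary sphere gives $\cW a_r\ne0$. Hence $a_{r+1}\neq0$.
\item If $\tau_{r+1}=\lambda_j$, use \eqref{exc} with a nonnegative $w$ of large support.
\item If $\tau_{r+1}>\lambda_j$, use the real sphere of radius $\varkappa_{r+1}$ and the formula $A_{r+1}(\theta)=-\frac1{4\pi}\int\phi_{\varkappa_{r+1}\theta}\,\cW a_r$.
\end{itemize}
So $(\mathrm I_{p-1})$ holds. Apply Lemma \ref{lem:bump} with the imaginary sphere of radius $\sqrt{\tau_p}$. For some $w$, the distorted Fourier transform of $G_{jkl}$ does not vanish on that sphere. By the eigenfunction expansion \cite{RS}, $\Pi(\tau_p)G_{jkl}\ne0$.

The map $w\mapsto\Pi(\tau_p)G_{jkl}$ is a continuous polynomial on $\mathscr W$, and we have shown that it is not zero. Its zero set is therefore closed and nowhere dense. There are finitely many triples $(j,k,l)$, so the first assertion follows.

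Conditions (V1)--(V4) are open, since the eigenvalues, eigenfunctions and resolvents depend continuously on $V$, and $n$ and $N$ are locally constant. It remains to approximate any $V$ by compactly supported potentials satisfying (V1)--(V2). First cut $V$ off. Then multiply it by a number close to $1$, which removes zero-energy states by the compactness of the Birman--Schwinger operator. If $\varphi,\varphi'$ are orthonormal in one eigenspace, a small multiple of $U\in C_c^\infty$ with $\int U\varphi\varphi'\neq0$ splits that eigenvalue. Once the eigenvalues are simple, their first variations are $\int U\varphi_m^2$. The $\varphi_m^2$ are linearly independent, because their decay rates differ. So a further small perturbation makes the eigenvalues rationally independent.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{main}]
The decomposition is given by Proposition \ref{prop:glob}. Since $v$ is bounded in $X$ and free waves disperse, conservation of the Gram operator gives
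\begin{equation}\label{gram}
\operatorname{Gr}(v(t))\to\operatorname{Gr}(u_0)-\operatorname{Gr}(u_+)\quad\text{in trace norm.}
\end{equation}
So the ordered eigenvalues of $\gamma_{v(t)}$ converge, and $\sigma(t)$ has a limit $\sigma_\infty$. Since $F\in L^2$, we have $F_*\in L^2$ and $F_*(t)\to0$.

\textbf{Case 1: $\sigma_\infty>0$.} By Proposition \ref{prop:rigid}, $\delta_*(t)\to0$. Apply \eqref{frozen} and \eqref{off} at each time $t$. With $\nu_l(t)=\Tr\pi_l[\gamma_{v(t)}]\gamma_{v(t)}$, they give
\[
\gamma_{v(t)}=\sum\nu_l(t)\pi_l[\gamma_{v(t)}]+o(1)\quad\text{in }\mathfrak S^1 .
\]
The vector $\nu(t)$ is continuous, and its decreasing rearrangement converges. Its limit set is therefore finite and connected, so $\nu(t)\to\nu$. By \eqref{stat}, $\gamma_{v(t)}\to\gamma_\nu$. This is alternative (i).

\textbf{Case 2: $\sigma_\infty=0$.} At each time let $\perp$ be the projection that attains $\sigma(t)$. By Lemma \ref{lem:perp}, $\|v^\perp(t)\|_X\lesssim\sigma(t)+F_*(t)\to0$. By \eqref{rankone}, $\cN(v(t))\to0$ in $Y$, and then \eqref{vdef} gives $P_cv(t)\to0$. It remains to prove that the $n\times n$ matrix
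\[
A(t)=e^{itH}P_d\gamma_{u(t)}P_de^{-itH}
\]
converges. Its limit then has rank at most one, which is alternative (ii).

The kernel of $[W[\gamma_u],\gamma_u]$ is
\[
\int\big(w(x-y)-w(x'-y)\big)\,\big(u(x)\wedge u(y)\big)\cdot\overline{\big(u(x')\wedge u(y)\big)}\,dy .
\]
We have $|u(x)\wedge u(y)|\le|u(x)||u^\perp(y)|+|u^\perp(x)||u(y)|$. Put $q=\|u^\perp\|_{L^6}$ and $J(y)=\epsilon|u^\perp(y)|+q|u(y)|$. Then
\begin{align*}
\int|\varphi_l(x)|\,|u(x)\wedge u(y)|\,dx&\lesssim J(y),\\
\int|w(x-y)\varphi_l(x)|\,|u(x)\wedge u(y)|\,dx&\le m(y)J(y),
\end{align*}
where $\|m\|_{L^1\cap L^\infty}\lesssim1$. Hence
\begin{equation}\label{Adot}
|\dot A|\lesssim\int mJ^2\,dy\lesssim q^2\lesssim\sigma^2+F_*^2+\|\eta\|_{L^6}^2 .
\end{equation}

Let $a(t)$ be the norm of the off-diagonal part of $A(t)$. By \eqref{Adot}, the variation of $A$ on $[t-1,t+1]$ tends to $0$. Since $P_du=P_dv$ and the eigenvalues $\lambda_l$ are distinct, it follows that $a(t)\lesssim\delta(t)+o(1)$.

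Fix $\beta_0>0$. For large $t$ with $a(t)\ge\beta_0$, Proposition \ref{prop:rigid} gives $\sigma(t)\le C_{\beta_0}F_*(t)$. So $\dot A$ is integrable on $\{t\geq0:a(t)\ge\beta_0\}$. In particular, $a$ can fall from $2\beta_0$ to $\beta_0$ only finitely many times.

If $\limsup a>0$, choose $2\beta_0<\limsup a$. Then $a\ge\beta_0$ for all large $t$, and $A$ converges. If instead $a\to0$, the diagonal of $A$ converges by \eqref{gram}, as in Case 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Write $H_\nu=H+W[\gamma_\nu]$, with eigenvalues $E_l$ and eigenprojections $\pi_l$. For $Q=\gamma-\gamma_\nu$,
\begin{equation}\label{en}
\mathcal E(\gamma)-\mathcal E(\gamma_\nu)=\Tr H_\nu Q+\tfrac12\Tr W[Q]Q .
\end{equation}
If $\gamma$ is unitarily equivalent to $\gamma_\nu$, then $Q=\sum q_af_a\otimes\bar f_a$ with at most $2n$ orthonormal $f_a$. By Young's inequality and $\|f_a\|_{L^{8/3}}^2\lesssim\|f_a\|_{H^1}$,
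\begin{equation}\label{quad}
|\Tr W[Q]Q|\lesssim\Big(\sum|q_a|\|f_a\|_{H^1}\Big)^2\lesssim\|\jp\nabla Q\|_{\rm HS}^2 .
\end{equation}

\textbf{(Stability.)} Assume $\nu_1\ge\dots\ge\nu_n\ge\nu_{n+1}:=0$. We use the partial sums $\Theta_j=\sum_{l\le j}\pi_l$. Then $Q=\sum_j(\nu_j-\nu_{j+1})Q_j$, where $Q_j=\Theta_j'-\Theta_j$ and $\Theta_j'$ is a projection of rank $j$. Let $\mu_j$ lie in the spectral gap of $H_\nu$ above $E_j$, at distance $\gtrsim1$ from the spectrum. The identity of \cite{BBHS} gives
\[
\Tr H_\nu Q_j=\Tr|H_\nu-\mu_j|Q_j^2\gtrsim\|\jp\nabla Q_j\|_{\rm HS}^2 .
\]
By the Cauchy--Schwarz inequality, $\Tr H_\nu Q\gtrsim\nu_1^{-1}\|\jp\nabla Q\|_{\rm HS}^2$. Since $\nu_1$ is small, \eqref{en} and \eqref{quad} show that the conserved energy controls $Q$. Hence $\gamma_\nu$ is stable.

\textbf{(Instability.)} Assume $k<j$ and $\nu_k<\nu_j$. Rotate the eigenfunctions of index $k$ and $j$ in their plane by a small angle $\theta\neq0$. This gives data $\gamma(0)$ that are unitarily equivalent to $\gamma_\nu$ and arbitrarily close to it. By \eqref{en} and \eqref{quad},
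\begin{equation}\label{lower}
\mathcal E(\gamma(0))-\mathcal E(\gamma_\nu)=-(\nu_j-\nu_k)(E_j-E_k)\sin^2\theta+O\big((\nu_j-\nu_k)^2\theta^2\big)<0 .
\end{equation}
Suppose that $\|\gamma(t)-\gamma_\nu\|_{\mathfrak S^1}\le\beta_0$ for all $t\ge0$, where $\beta_0$ is small depending only on $\nu$. Weak limit points of $\gamma(t)$ then have rank at least two. So alternative (i) of Theorem \ref{main} holds, with a limit $\gamma_{\nu^+}$ satisfying $|\nu^+-\nu|\lesssim\beta_0$.

By \eqref{gram} and the min-max principle, each ordered eigenvalue of $\gamma_{\nu^+}$ is at most the corresponding one of $\gamma_\nu$. For small $\beta_0$, a permutation that orders $\nu^+$ also orders $\nu$. Hence $\nu_l^+\le\nu_l$ for all $l$. By \eqref{stat},
\[
\mathcal E(\gamma_{\nu^+})\ge\mathcal E(\gamma_\nu).
\]

On the other hand, we may take $u$ with $n$ components, bounded in $H^1$. Along a sequence of times, $v$ converges in $L^2$ to some $v_+$ with $\gamma_{v_+}=\gamma_{\nu^+}$. Since the free wave disperses, $u\to v_+$ weakly in $H^1$ and strongly in $L^q$ for $2<q<6$. The potential and interaction energies converge, and the kinetic energy is lower semicontinuous. Thus $\mathcal E(\gamma(0))\ge\mathcal E(\gamma_{\nu^+})\ge\mathcal E(\gamma_\nu)$. This contradicts \eqref{lower}.
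\end{proof}

\end{document}
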